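\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\E}{\mathbb E}
\newcommand{\gm}{\mathcal G}
\newcommand{\Ord}{\mathcal O}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\begin{document}

\title[Optimal systolic inequalities in large genus]{An asymptotically
optimal systolic inequality for almost every Riemann surface}
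\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine asymptotically the optimal systolic ratio of almost every
conformal class of large genus~$g$. On a Weil--Petersson random Riemann
surface, the largest systole of a conformal metric of area $4\pi(g-1)$
lies between $\log g+\frac12\log\log g-O(1)$ and
$\log g+\frac32\log\log g+O(1)$. The optimal ratio is therefore
asymptotic to $\log^2 g/(4\pi g)$. Negatively curved metrics achieve this
value, and extremal metrics converge in $L^2$ to the hyperbolic one. For
principal congruence surfaces, the optimal ratio is shown to be
asymptotic to $4\log^2 g/(9\pi g)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Conformal classes of large genus}
\label{s1}

Loewner's inequality for the torus and Pu's inequality for the projective
plane \cite{Pu} rest on one principle: the metric of constant curvature
has the best systolic ratio in its conformal class. The principle fails
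on every Riemann surface of genus at least two, because the finitely many
shortest hyperbolic geodesics do not cover the surface. We will see that
it returns, in an asymptotic form, when the genus is large.

The systolic geometry of surfaces has advanced considerably of late.
Loewner's inequality is now known in every positive genus \cite{CV, Li}.
Extremal nonpositively curved metrics are known to be piecewise flat
\cite{KS21}, and hyperbolic surfaces with systole at least
$\log g-12\log\log g$ have been found in every large genus \cite{Cai}.

Let $X$ be a closed Riemann surface of genus $g\ge2$. Its hyperbolic
metric $\gm_X$ has area $A=4\pi(g-1)$. For a function $f$ on $X$, we
write $\langle f\rangle$ for its mean with respect to hyperbolic area,
and set $\|f\|=\langle f^2\rangle^{1/2}$. A \emph{conformal metric} is a
metric $\rho^2\gm_X$, where $\rho\geq0$ is a Borel function with
$0<\|\rho\|<\infty$. Its area equals $A$ precisely when $\|\rho\|=1$. Its
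systole $\sys(\rho)$ is the infimum of the $\rho$-lengths of the
noncontractible rectifiable loops. The \emph{optimal systolic ratio} of
$X$ is
\[
\SR(X)=\sup_\rho\frac{\sys(\rho)^2}{\area(\rho)} .
\]
Let $\SR_0(X)\le\SR(X)$ be the same supremum over the smooth conformal
metrics of nonpositive curvature.

Finding $\SR(X)$ is the conformal systolic problem of \cite{Bav}. It is
also the minimal area problem of closed string field theory
\cite{Zw, HZ}. Even in genus two it is delicate. Katz and Sabourau
\cite{KS06} showed that the best CAT(0) metric in this genus is conformal
to the Bolza surface, and placed the optimal ratio of that class in the
interval $[0.8,1.05]$.

In large genus, Gromov \cite{Gr83, Gr96} proved that
$\SR(X)=O(\log^2 g/g)$, and Katz and Sabourau \cite{KS05} obtained
\begin{equation}
\label{e11}
\SR(X)\le(1+o(1))\frac{\log^2 g}{\pi g}.
\end{equation}
The order of magnitude is attained by congruence surfaces, whose
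hyperbolic systole is at least $\frac43\log g-O(1)$, see \cite{BS, KSV}.
To our knowledge, the sharp constant has not been found for any sequence
of conformal classes attaining this order. We find it for almost all
conformal classes. Equip the moduli space $\mathcal M_g$ with its
Weil--Petersson probability measure.

\begin{theorem}
\label{main}
For every $\varepsilon>0$ there is a constant $C$ such that, for all
large $g$, the following holds for $X\in\mathcal M_g$ with probability at
least $1-\varepsilon$.
\begin{enumerate}
\item
There is a smooth, negatively curved conformal metric of area $A$ on $X$
with
\[
\sys(\rho)\ge\log g+\tfrac12\log\log g-C.
\]
\item
Every conformal metric of area $A$ on $X$ satisfies
\begin{equation}
\label{e12}
\sys(\rho)+\tfrac14\|\rho-1\|^2\log g\le\log g+\tfrac32\log\log g+C .
\end{equation}
\end{enumerate}
\end{theorem}

Comparing the two parts, we obtain at once the following.

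\begin{corollary}
\label{cor}
For such a surface $X$, both $\SR(X)$ and $\SR_0(X)$ are equal to
\[
\Bigl(1+O\Bigl(\frac{\log\log g}{\log g}\Bigr)\Bigr)
\frac{\log^2 g}{4\pi g}.
\]
Every conformal metric of area $A$ whose systole is at least the bound in
{\rm(1)}, and in particular every extremal metric, satisfies
\[
\|\rho-1\|^2\le\frac{4\log\log g+8C}{\log g}.
\]
\end{corollary}

Thus a typical conformal class attains Gromov's order of magnitude, the
restriction to nonpositive curvature costs nothing asymptotically, and
the extremal metric is close to the hyperbolic one. The hyperbolic metric
itself is far from optimal, since its systole is bounded in probability
\cite{MP}.

Our second result treats the congruence surfaces. Let $B$ be a quaternion
division algebra over a totally real number field $F$, split at exactly
one real place, and let $\Ord\subset B$ be a maximal order. For an ideal
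$I\subset\Ord_F$, let $\Gamma(I)$ be the group of elements of $1+I\Ord$
of reduced norm one, and set $X_I=\Gamma(I)\backslash\Hy$. The Hurwitz
towers of \cite{KSV} are of this form.

\begin{theorem}
\label{arith}
As the norm of $I$ tends to infinity, every conformal metric of area $A$
on the surface $X_I$ of genus $g$ satisfies
\[
\sys(\rho)+\tfrac13\|\rho-1\|^2\log g\le\bigl(\tfrac43+o(1)\bigr)\log g,
\]
uniformly in $\rho$. The hyperbolic metric is asymptotically optimal in
its conformal class, and
\[
\SR(X_I)\sim\SR_0(X_I)\sim\frac{4\log^2 g}{9\pi g}.
\]
\end{theorem}

Section~\ref{s2} contains the counting estimates on random surfaces. The
metric of Theorem~\ref{main}(1) is built in Section~\ref{s3}.
Inequality~\eqref{e12} is proved in Section~\ref{s4}, and
Theorem~\ref{arith} in Section~\ref{s5}.

\begin{remark}
We do not determine the asymptotics of the supremum of $\SR(X)$ over all
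of $\mathcal M_g$. Nor do we determine the coefficient of $\log\log g$ in
Theorem~\ref{main} beyond the interval $[\frac12,\frac32]$.
\end{remark}

\section{Pairs of geodesics on a random surface}
\label{s2}

Throughout, $g$ is large, $\E$ denotes expectation on $\mathcal M_g$, and
geodesics are hyperbolic and unoriented. We abbreviate
\[
s(t)=\sinh(t/2).
\]

Let $V_{g,n}(b_1,\dots,b_n)$ be the Weil--Petersson volume of the moduli
space of genus $g$ surfaces with geodesic boundary components of lengths
$b_i$. Set $V_{g,n}=V_{g,n}(0,\dots,0)$ and $V_g=V_{g,0}$. For fixed $n$
and all $g\ge1$, we have
\begin{equation}
\label{e21}
1-O\Bigl(\frac{\sum b_i^2}{g}\Bigr)\le
\frac{V_{g,n}(b_1,\dots,b_n)}{V_{g,n}\prod_i 2s(b_i)/b_i}\le1,
\end{equation}
see \cite[Proposition 3.1]{MP} and \cite[Lemma 22]{NWX}. By
\cite[Theorem 1.2]{Mi13}, the following ratios are all $1+O(1/g)$:
\begin{equation}
\label{e22}
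\frac{V_{g-1,2}}{V_g},\qquad 2\pi A\,\frac{V_{g-1,1}}{V_g},\qquad
2\pi A\,\frac{V_{g-2,3}}{V_g}.
\end{equation}
By \cite[Section 3]{Mi13}, we also have
\begin{equation}
\label{e23}
\sum_{h=1}^{g-1}V_{h,1}V_{g-h,1}=O\Bigl(\frac{V_g}{g}\Bigr),\qquad
\sum_{h=1}^{g-2}V_{h,2}V_{g-1-h,1}=O\Bigl(\frac{V_g}{g^2}\Bigr).
\end{equation}

Mirzakhani's integration formula \cite{Mi07}, \cite[Theorem 2.2]{MP}
concerns the mapping class group orbit of an ordered tuple of disjoint
simple closed geodesics $\gamma_1,\dots,\gamma_k$. For $f\ge0$, the sum
over this orbit satisfies
\begin{equation}
\label{e24}
\E\sum f\bigl(\ell(\gamma_1),\dots,\ell(\gamma_k)\bigr)
=\frac{\kappa}{V_g}\int_{\R_+^k} f(b)\,V(b)\,b_1\cdots b_k\,db .
\end{equation}
Here $V(b)$ is the product of the volumes associated with the
complementary components, and $0<\kappa\le1$. For a single nonseparating
curve, $\kappa=\frac12$.

\begin{lemma}
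\label{first}
Let $f\ge0$ and $L\ge1$.
\begin{enumerate}
\item[(a)]
If $f$ is supported in $[0,L]$, the sum over the simple nonseparating
closed geodesics satisfies
\[
\E\sum f(\ell(\gamma))=\bigl(1+O(L^2/g)\bigr)\int
f(\ell)\frac{2s(\ell)^2}{\ell}\,d\ell.
\]
\item[(b)]
The expected sum over all simple closed geodesics is at most an absolute
constant times $\int f(\ell)s(\ell)^2\ell^{-1}d\ell$.
\item[(c)]
Consider the ordered triples of distinct closed geodesics that bound a
pair of pants, at most one of them being separating. If $b_1,b_2,b_3$ are
their lengths, then
\[
\E\sum f(b_1,b_2,b_3)\le\bigl(1+O(1/g)\bigr)\frac4{\pi A}
\int f\,s(b_1)s(b_2)s(b_3)\,db .
\]
\item[(d)]
The expected number of simple nonseparating closed geodesics of length at
most $L$ that lie in a one-holed torus with geodesic boundary of length
at most $M$ is $O(L^2e^{M/2}/g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
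Insert \eqref{e21}--\eqref{e23} into \eqref{e24}. In (a), the complement
has type $(g-1,2)$. In (b), the separating curves are handled by the
first sum in \eqref{e23}. In (c), the complement of the pair of pants
either has type $(g-2,3)$, which gives the main term, or has two
components of types $(h,2)$ and $(g-1-h,1)$, which are handled by the
second sum. In (d), cutting along the geodesic and the boundary of the
torus bounds the expectation by
$V_g^{-1}\int_0^L\!\int_0^M\ell\, b\,V_{g-1,1}(b)\,db\,d\ell$.
\end{proof}

The relative position of two lines $\lambda,\lambda'\subset\Hy$ without a
common endpoint is described by one number $c\ge0$. We set
$c=|\cos\theta|$ if they cross at angle $\theta$, and $c=\cosh d$ if they
are at distance $d>0$.

\begin{definition}
A \emph{simple contact} is an ordered pair $(\gamma,\gamma')$ of simple
nonseparating closed geodesics, together with data of one of two kinds.
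Either they intersect exactly once, and we record the intersection point.
Or they are disjoint, and we record a simple common perpendicular whose
interior avoids both. In either case, a simple contact determines a
number $c$ as above.
\end{definition}

The next lemma shows that the expected density of simple contacts has the
same bound for both kinds, and that this bound does not depend on $c$.
The passage from boundary lengths to geometric coordinates follows an
idea of Anantharaman and Monk \cite{AM}.

\begin{lemma}
\label{contact}
For $f\ge0$, the sum over all simple contacts satisfies
\[
\E\sum f(\ell,\ell',c)\le\bigl(1+O(1/g)\bigr)\frac8{\pi A}
\int_{\R_+^3} f(\ell,\ell',c)\,s(\ell)^2s(\ell')^2\,d\ell\,d\ell'\,dc,
\]
where $\ell,\ell'$ are the lengths of $\gamma,\gamma'$.
\end{lemma}

\begin{proof}
Suppose first that $\gamma$ and $\gamma'$ are disjoint. The common
perpendicular is a seam of a pair of pants bounded by $\gamma,\gamma'$
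and a third geodesic $\beta$, and the triple determines the contact. The
geodesic $\beta$ differs from $\gamma$ and $\gamma'$, since otherwise one
of these two would separate. Its length $b$ is given by the hexagon
formula \cite[Chapter 2]{Bu}:
\begin{equation}
\label{e25}
\cosh\tfrac b2=s(\ell)s(\ell')\,c-\cosh\tfrac\ell2\cosh\tfrac{\ell'}2 .
\end{equation}
For fixed $\ell,\ell'$ we get $s(b)\,db=2s(\ell)s(\ell')\,dc$. Hence
Lemma~\ref{first}(c) gives the desired bound in the range $c>1$.

Now suppose that the curves intersect once. They fill a one-holed torus
whose boundary $\beta$ has length $b$. There are two ways to orient them
with intersection number $+1$, and such oriented pairs form a single
mapping class group orbit. The stabilizer of an oriented pair consists of
the mapping classes supported outside the torus, including the Dehn twist
about $\beta$. Let $\tau\in\R$ be the twist parameter along $\gamma$.
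Unfolding the sum in Fenchel--Nielsen coordinates, as in the proof of
\eqref{e24}, and then using \eqref{e21}, we obtain
\begin{equation}
\label{e26}
\begin{aligned}
\E\sum f&=\frac1{2V_g}\int f\; b\,V_{g-1,1}(b)\,db\,d\tau\,d\ell\\
&\le\frac{V_{g-1,1}}{V_g}\int f\; s(b)\,db\,d\tau\,d\ell .
\end{aligned}
\end{equation}

Cut the torus along $\gamma$, and let $h$ be the distance between the two
copies of $\gamma$. By \eqref{e25}, we have
$\cosh\frac b2=2s(\ell)^2s(h)^2-1$. Thus, for fixed $\ell$,
\[
s(b)\,db=4s(\ell)^2s(h)\cosh\tfrac h2\,dh .
\]
Normalize $\tau$ to vanish when $\gamma'$ is perpendicular to $\gamma$.
In the universal cover, $\gamma'$ passes through the midpoint of the
common perpendicular of two consecutive lifts of $\gamma$. This produces
a right triangle with legs $|\tau|/2$ and $h/2$ and hypotenuse $\ell'/2$.
Consequently $(\tau/2,h/2)$ are the Fermi coordinates, and
$(\ell'/2,\theta)$ the polar coordinates, of one and the same point of a
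hyperbolic half-plane. Here $\theta\in(0,\pi)$ is the angle of
intersection. The sine rule and a comparison of area elements give
\[
s(h)=s(\ell')\sin\theta,\qquad
\cosh\tfrac h2\,dh\,d\tau=2s(\ell')\,d\ell'\,d\theta .
\]
Therefore
\[
s(b)\,db\,d\tau=8s(\ell)^2s(\ell')^2\sin\theta\,d\ell'\,d\theta .
\]
The map $\theta\mapsto|\cos\theta|$ sends $\sin\theta\,d\theta$ to
$2\,dc$ on $[0,1)$. Now \eqref{e26} and \eqref{e22} give the desired
bound in the range $c<1$.
\end{proof}

\section{A negatively curved metric with large systole}
\label{s3}

Large systoles have so far been obtained by choosing the hyperbolic
surface with care, either arithmetically \cite{BS, KSV} or by special
constructions such as \cite{Cai}. Here the conformal class is given, and
we lengthen its short geodesics. The resulting ratio is compared with the
other constants in Figure~\ref{fig}.

\begin{figure}[ht]
\renewcommand{\arraystretch}{1.6}
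\[
\begin{tabular}{|c||c|c|c|}
\hline
 & random $X$ & congruence $X_I$ & every $X$\\
\hline\hline
$\sys/\log g$ & $1$ & $4/3$ & $\le2$\\
\hline
$g\SR(X)/\log^2 g$ & $1/(4\pi)$ & $4/(9\pi)$ & $\le1/\pi$\\
\hline
\end{tabular}
\]
\caption{\textsf{Limiting constants for optimal metrics of area $A$}}
\label{fig}
\end{figure}

The building block is the classical extremal metric of an annulus, namely
the flat cylinder, cf.~\cite{Ma}.

\begin{proposition}
\label{metric}
For every $X$ and all $L,\delta>0$, there is a smooth conformal metric on
$X$ with the following properties:
\begin{enumerate}
\item its curvature is negative;
\item its systole is at least $L$;
\item its area is at most
\[
A+\delta+\pi\sum_\gamma
\frac{(L^2-\ell(\gamma)^2)^{3/2}}{L\,\ell(\gamma)},
\]
where $\gamma$ runs over the simple closed geodesics shorter than $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma$ be such a geodesic, of length $\ell$. In Fermi coordinates,
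the annular cover of $X$ associated with $\gamma$ has the metric
$dy^2+\cosh^2y\,dt^2$, where $t\in\R/\ell\Z$. On this cover, set
\[
\rho_\gamma=\frac{L}{\ell\cosh y}.
\]
Then $\Delta\log\rho_\gamma=-1$, where
$\Delta=\operatorname{div}\nabla$. The $\rho_\gamma$-length element is at
least $(L/\ell)|dt|$, so every noncontractible loop of the annulus has
$\rho_\gamma$-length at least $L$.

Define $\rho$ on $X$ by
\[
\rho(x)=\max\Bigl\{1,\ \max_\gamma
\frac{L}{\ell(\gamma)\cosh\dist(x,\gamma)}\Bigr\}.
\]
On $\Hy$, the function $u=\log\rho$ is locally the maximum of $0$ and
finitely many lifts of the functions $\log\rho_\gamma$. Hence $u$ is
continuous, and $\Delta u\ge-1$ in the sense of distributions.

Convolution with a smooth radial probability kernel of small support
preserves this inequality. Multiply the result by a number slightly
smaller than $1$ and add a small constant. We obtain a smooth function
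$u'\ge u$ on $X$, as close to $u$ as we wish in the uniform norm, with
$\Delta u'>-1$. The metric $e^{2u'}\gm_X$ has curvature
$-e^{-2u'}(1+\Delta u')<0$, which proves item~1.

A shortest noncontractible loop of this metric is simple, hence freely
homotopic to a simple closed geodesic $\gamma$. If $\ell(\gamma)\ge L$,
its length is at least $L$ because $\rho\ge1$. Otherwise the loop lifts
to the annular cover of $\gamma$, where $\rho\ge\rho_\gamma$. This proves
item~2.

Finally, $\area(\rho)-A$ is at most the sum, over all $\gamma$, of the
integrals of $(\rho_\gamma^2-1)_+$ over the annular covers. Set
$\mu=L/\ell$. The corresponding integral equals
\begin{align*}
\ell\int_{\cosh y\le\mu}\Bigl(\frac{\mu^2}{\cosh y}-\cosh y\Bigr)dy
&\le\ell(\mu^2-1)\int_{\cosh y\le\mu}\frac{dy}{\cosh y}\\
&=2\ell(\mu^2-1)\arccos(1/\mu).
\end{align*}
Since $\arccos(1/\mu)\le\frac\pi2\sqrt{1-\mu^{-2}}$, item~3 follows.
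\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(1)}]
Take $L=\log g+\frac12\log\log g$ and $\delta=1$. We have
$s(\ell)^2/\ell^2=O(e^\ell(1+\ell)^{-2})$, and
$(1+\ell)(1+L-\ell)\ge1+L$ for $0\le\ell\le L$. By Lemma~\ref{first}(b),
the expectation of the sum in Proposition~\ref{metric} is at most a
constant times
\[
L^{1/2}\int_0^L(L-\ell)^{3/2}\frac{e^\ell}{(1+\ell)^2}\,d\ell
=O\bigl(e^LL^{-3/2}\bigr)=O(g/L).
\]
By Markov's inequality, with probability at least $1-\varepsilon/2$, the
metric has area at most $(1+C_1/L)A$, where $C_1$ depends only on
$\varepsilon$. Rescaled to area $A$, it has systole at least $L-C_1/2$.
\end{proof}

\section{Collars and their second moment}
\label{s4}

We begin with an inequality that holds on every hyperbolic surface. It is
a form of the length-area method, cf.~\cite{Bav}, in which closed
geodesics play the role they have in Katok's work \cite{Ka}. The defect
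term is modeled on \cite{HKK}.

\begin{proposition}
\label{collar}
Consider finitely many primitive closed geodesics $\gamma$ on $X$, of
length at most $L$, with weights $w_\gamma>0$. Let $0<r\le1$. For
$x\in\Hy$, let $D(x)$ be the total weight of their lifts that pass within
distance $r$ of $x$. View $D$ as a function on $X$, and set
$\eta=\|D/\langle D\rangle-1\|$. Then every conformal metric of area $A$
satisfies
\[
\sys(\rho)+\tfrac L4\|\rho-1\|^2\le L(1+r^2)(1+\eta^2).
\]
\end{proposition}

\begin{proof}
For $|y|\le r$, let $\gamma_y$ be the curve at signed distance $y$ from
$\gamma$ in its annular cover, projected to $X$. It is noncontractible.
The area element in Fermi coordinates is $\cosh y\,dt\,dy$, and the
length element of $\gamma_y$ is $\cosh y\,dt$. Hence
\begin{gather*}
\int_X\rho D=\sum_\gamma w_\gamma\int_{-r}^r
\Bigl(\int_{\gamma_y}\rho\Bigr)dy\ge2r\sys(\rho)\sum_\gamma w_\gamma,\\
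\int_XD=2\sinh r\sum_\gamma w_\gamma\ell(\gamma)\le
2L\sinh r\sum_\gamma w_\gamma .
\end{gather*}
Since $\sinh r\le r(1+r^2)$, it follows that
$\sys(\rho)\le L(1+r^2)\langle\rho D\rangle/\langle D\rangle$.

Let $v=\|\rho-1\|$. The condition $\|\rho\|=1$ gives
$\langle\rho\rangle=1-v^2/2$. By the Cauchy--Schwarz inequality,
\[
\frac{\langle\rho D\rangle}{\langle D\rangle}
=\langle\rho\rangle+\Bigl\langle(\rho-1)
\Bigl(\frac D{\langle D\rangle}-1\Bigr)\Bigr\rangle
\le1-\frac{v^2}2+v\eta\le1+\eta^2-\frac{v^2}4 .\qedhere
\]
\end{proof}

To obtain the optimal constant, we need geodesics of length close to
$\log g$ whose collars cover $X$ almost evenly. We find them by the
second moment method, as used for other purposes in \cite{MP, NWX}. For
the rest of the section, set
\[
L=\log g+\tfrac32\log\log g,\qquad r=L^{-1/2},\qquad
\Lambda=\int_{L-1}^L2s(\ell)^2\,d\ell .
\]
Note that $\Lambda$ has the order of $e^L$.

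\begin{definition}
A simple nonseparating closed geodesic with length in $[L-1,L]$ is
\emph{good} if any two of its lifts to $\Hy$ are at distance greater than
$L/2+2$.
\end{definition}

\begin{lemma}
\label{good}
The expected total length of the good geodesics is
$(1+O(g^{-1/3}))\Lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{first}(a), the expected total length of all simple
nonseparating geodesics with length in $[L-1,L]$ is
$(1+O(L^2/g))\Lambda$. Suppose that such a geodesic $\gamma$ is not good,
and put $w=L/2+2$.

The maximal embedded collar of $\gamma$ provides an essential simple arc
$\alpha$ of length at most $w$. This arc is perpendicular to $\gamma$ at
both ends, and its interior avoids $\gamma$. If $\alpha$ joins opposite
sides of $\gamma$, then $\gamma$ lies in a one-holed torus with boundary
of length at most $2L+2w$.

If $\alpha$ returns to the same side, it determines a pair of pants
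bounded by $\gamma$ and two geodesics $\beta_1,\beta_2$ of total length
at most $L+2w$. Should one of these coincide with $\gamma$, the other
bounds a one-holed torus containing $\gamma$, and we are in the previous
situation. Otherwise, since $\gamma$ does not separate, the three
geodesics are distinct and at most one of them separates.

By Lemma~\ref{first}(c) and (d), the expected number of geodesics
$\gamma$ arising in these ways is $O(L^2e^{L+w}/g)$. Their expected total
length is therefore $O(L^3e^{L/2}\Lambda/g)=O(g^{-1/3}\Lambda)$.
\end{proof}

\begin{lemma}
\label{once}
Write $X=\Gamma\backslash\Hy$. Consider the $\Gamma$-orbits of ordered
pairs of distinct lifts of good geodesics that lie at distance at most
$1$ from each other. Each such orbit comes from a simple contact, and
distinct orbits come from distinct simple contacts.
\end{lemma}

\begin{proof}
The two lines project to distinct good geodesics $\gamma,\gamma'$. We
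claim that the ordered pair $(\gamma,\gamma')$ accounts for only one
orbit. Otherwise there are a lift $\lambda'$ of $\gamma'$ and two lifts
$\lambda_1,\lambda_2$ of $\gamma$, both within distance $1$ of
$\lambda'$, that are inequivalent under the stabilizer of $\lambda'$.
Translate $\lambda_2$ by this stabilizer so that the points of $\lambda'$
nearest to $\lambda_1$ and to $\lambda_2$ are at most $L/2$ apart. Then
$\dist(\lambda_1,\lambda_2)\le L/2+2$, which contradicts the goodness of
$\gamma$.

If the two lines cross, it follows that $\gamma$ and $\gamma'$ intersect
exactly once. If they do not, then $\gamma$ and $\gamma'$ are disjoint,
and the common perpendicular of the lines projects to a shortest arc from
$\gamma$ to $\gamma'$. Such an arc is simple, and its interior avoids
both curves.
\end{proof}

Let $a(c)$ be the area of the intersection of the $r$-neighborhoods of
two lines in relative position $c$.

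\begin{lemma}
\label{crofton}
We have $\int_0^\infty a(c)\,dc=2\pi\sinh^2r$.
\end{lemma}

\begin{proof}
We use the Crofton measure on the space of lines \cite{San}, for which
the lines meeting a disk of radius $r$ have measure $2\pi\sinh r$. Fix a
line $\lambda$ with arclength coordinate $t$. On the lines crossing
$\lambda$, the measure is $\sin\theta\,dt\,d\theta$. On the lines lying
on a given side of $\lambda$ at distance $y$, it is $\sinh y\,dt\,dy$,
where $t$ is the foot of the common perpendicular. In both ranges, its
image in the coordinates $(t,c)$ is $2\,dt\,dc$.

Let $Q$ be the set of points within distance $r$ of $\lambda$ whose
projection satisfies $0\le t\le1$. Its area is $2\sinh r$. Integrate,
over all lines $\lambda'$, the area of the part of $Q$ within distance
$r$ of $\lambda'$. Integrating first over the translates of $\lambda'$
along $\lambda$ gives $2\int a(c)\,dc$. Integrating first over the lines,
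for a fixed point of $Q$, gives $2\sinh r\cdot2\pi\sinh r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(2)}]
Let $D$ be the function of Proposition~\ref{collar} for the family of
good geodesics, all with weight one. Set
\[
m=\frac{2\Lambda\sinh r}{A}.
\]
Then $m$ has the order of $e^Lr/g$, that is, the order of $L$. By
Lemma~\ref{good},
\begin{equation}
\label{e41}
\E\langle D\rangle=(1+O(g^{-1/3}))\,m .
\end{equation}

The function $D^2-D$ counts ordered pairs of distinct lifts passing
within distance $r$ of a point. Such a pair has trivial stabilizer in
$\Gamma$. Therefore
\[
\int_X(D^2-D)=\sum a(c),
\]
where the sum runs over the $\Gamma$-orbits of ordered pairs of distinct
lifts of good geodesics. Only pairs at distance at most $2r\le1$
contribute. By Lemmas~\ref{once}, \ref{contact} and \ref{crofton},
\begin{align*}
\E\int_X(D^2-D)&\le\bigl(1+O(1/g)\bigr)\frac8{\pi A}
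\Bigl(\frac\Lambda2\Bigr)^2\,2\pi\sinh^2r\\
&=\bigl(1+O(1/g)\bigr)\,m^2A .
\end{align*}
Combining this with \eqref{e41}, we obtain
\[
\E\,\Bigl\|\frac Dm-1\Bigr\|^2
=\frac{\E\langle D^2\rangle}{m^2}-\frac{2\,\E\langle D\rangle}m+1
\le\frac1m+O(g^{-1/3})=O(1/L).
\]

Thus, with probability at least $1-\varepsilon/2$, we have
$\|D/m-1\|^2\le C_2/L$, where $C_2$ depends only on $\varepsilon$. For
large $g$, this implies $\langle D\rangle\ge m/2$. Since
$\|D-\langle D\rangle\|\le\|D-m\|$, we conclude that $\eta^2\le4C_2/L$.
Proposition~\ref{collar} now shows that every conformal metric of area
$A$ satisfies
\[
\sys(\rho)+\tfrac L4\|\rho-1\|^2\le(L+1)(1+4C_2/L)\le L+1+8C_2 .
\]
This proves \eqref{e12}.
\end{proof}

\begin{remark}
The loops used above are homotopic to simple nonseparating curves. Hence
Theorem~\ref{main} and Corollary~\ref{cor} also hold for the homology
systole, with coefficients in $\Z$ or $\Z/2\Z$.
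\end{remark}

\section{Arbitrary metrics on congruence surfaces}
\label{s5}

Let $n$ be the degree of $F$. We regard $F$ as a subfield of $\R$ by
means of the real place at which $B$ splits. Let $\Ord^1$ be the group of
elements of $\Ord$ of reduced norm one; it acts cocompactly on $\Hy$. By
strong approximation, the index of $\Gamma(I)$ in $\Ord^1$ has the order
of $N(I)^3$, where $N(I)$ is the norm of $I$. Hence
\begin{equation}
\label{e51}
\log g=3\log N(I)+O(1).
\end{equation}

We recall the lower bound of \cite{BS, KSV}. Let $1+x\in\Gamma(I)$ with
$x\ne0$. Then $\tr(1+x)-2=-\nrd(x)$ is a nonzero element of $I^2$. Its
images at the other real places have absolute value at most $4$, so its
own absolute value is at least $N(I)^2/4^{n-1}$. Consequently, for $N(I)$
large, $X_I$ is a closed hyperbolic surface with
\begin{equation}
\label{e52}
\sys(\gm_{X_I})\ge4\log N(I)-O(1)=\tfrac43\log g-O(1).
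\end{equation}

For the upper bound, random geodesics are replaced by arithmetic ones.
Let $K$ be a quadratic extension of $F$ in which the distinguished real
place splits. Every embedding $\Ord_K\to\Ord$ has an \emph{axis} in
$\Hy$, namely the common axis of the hyperbolic elements in its image. We
use Duke's theorem \cite{Du} in the general form proved in
\cite[Theorem 4.6]{ELMV}.

\begin{theorem}[\cite{Du, ELMV}]
\label{duke}
Let $K_i$ be a sequence of such extensions. Assume that each $\Ord_{K_i}$
embeds in $\Ord$, and that the discriminants tend to infinity. Then there
are measures $\nu_i$ on the space of lines of $\Hy$ that converge
weak-$*$ to the Crofton measure, where each $\nu_i$ is a finite positive
combination of counting measures on $\Ord^1$-orbits of axes of embeddings
$\Ord_{K_i}\to\Ord$.
\end{theorem}

The result of \cite{ELMV} is stated adelically, so we indicate the
translation. Let $\mathbf G=B^\times/F^\times$. An embedding
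$\iota\colon\Ord_{K_i}\to\Ord$ defines a torus
$\mathbf T\subset\mathbf G$, and hence a toral set
$\mathbf T(F)\backslash\mathbf T(\mathbb A)g_\infty$. Here $g_\infty$
conjugates $\mathbf T$ to a fixed torus at the infinite places. The cited
theorem says that every weak-$*$ limit of the Haar measures on these sets
is invariant under the adelic group of elements of reduced norm one.

Divide by the image of $\widehat\Ord^\times$ and by the compact
archimedean factors. The connected components then form a finite group,
in which the toral set is uniformly distributed on a subgroup. Thus the
identity component carries mass bounded away from zero. This component is
the quotient of $\mathrm{PSL}_2(\R)$ by a lattice containing the image of
$\Ord^1$. The toral set meets it in finitely many closed orbits of the
geodesic flow, whose lifts are axes of conjugates of $\iota$ that send
$\Ord_{K_i}$ into $\Ord$. These orbits equidistribute, which is the
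statement above.

\begin{lemma}
\label{field}
For each ideal $I$, one can choose a quadratic extension $K$ of $F$, in
which the distinguished real place splits, such that the following hold
as $N(I)\to\infty$:
\begin{enumerate}
\item
the ring $\Ord_K$ embeds in $\Ord$, and the discriminant of $K$ tends to
infinity;
\item
the axis of every embedding $\Ord_K\to\Ord$ projects to a closed geodesic
of $X_I$ of length at most $(4+o(1))\log N(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a prime $\mathfrak q$ of $F$ at which $B$ is unramified, with
$N(\mathfrak q)\to\infty$ and $N(\mathfrak q)=N(I)^{o(1)}$. Let
$\mathfrak m$ be the product of $\mathfrak q$ and the primes at which $B$
ramifies, and set $J=I^2\mathfrak m^2$. Choose $\tau_0\in I^2$ with
$v_{\mathfrak p}(\tau_0)=2v_{\mathfrak p}(I)+1$ for all
$\mathfrak p\mid\mathfrak m$.

There is a constant $C_F$ such that every box in $F\otimes\R=\R^n$ with
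sides parallel to the axes and volume at least $C_FN(J)$ meets every
coset of $J$. Indeed, multiplication by a suitable element of $F$ carries
$J$ to one of finitely many ideal class representatives. A further
multiplication by a unit makes the sides of the box comparable to one
another. Hence there is an element $\tau\in\tau_0+J$ with
\[
0<\tau\le C_FN(J)=N(I)^{2+o(1)},
\]
whose images at the other real places lie in $(-4,0)$.

Let $K=F(z)$, where $z^2-(2+\tau)z+1=0$. The distinguished real place
splits in $K$, and the other real places become complex. The element $z$
is a unit of relative norm one, and
\begin{equation}
\label{e53}
(z-1)^2=\tau z .
\end{equation}
The valuation of $\tau$ is odd at every prime dividing $\mathfrak m$, so
\eqref{e53} shows that all these primes ramify in $K$. In particular, the
discriminant of $K$ tends to infinity. Moreover, no ramified place of $B$
splits in $K$, so $K$ embeds in $B$. Since $K/F$ is ramified at a finite
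prime, $\Ord_K$ embeds in every maximal order of $B$, by \cite{CF}. This
proves item~1.

As $\tau\in I^2$, equation \eqref{e53} also gives $z-1\in I\Ord_K$. Every
embedding $\Ord_K\to\Ord$ therefore sends $z$ to an element of
$\Gamma(I)$ of trace $2+\tau$. Its translation length is at most
$2\log(2+\tau)$, which proves item~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
Consider any sequence of ideals with $N(I)\to\infty$. Let $\nu_I$ be the
measures given by Theorem~\ref{duke} for the fields of
Lemma~\ref{field}. By that lemma and \eqref{e51}, the measure $\nu_I$
defines a finite weighted family of primitive closed geodesics on $X_I$,
of length at most $L=(\frac43+o(1))\log g$.

Fix $0<r\le1$. The function of Proposition~\ref{collar} is
\[
D(x)=\nu_I\{\lambda:\dist(x,\lambda)\le r\},
\]
and it is invariant under $\Ord^1$. The boundary of this set of lines has
Crofton measure zero, so $D(x)\to2\pi\sinh r$ for every $x$. On a compact
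fundamental domain for $\Ord^1$, the function $D$ is bounded by the
$\nu_I$-measure of a fixed compact set of lines, hence uniformly bounded.
By dominated convergence, $\eta\to0$.

Since $r$ is arbitrary and $\|\rho-1\|^2\le2$, Proposition~\ref{collar}
yields the inequality of the theorem. Together with \eqref{e52}, it gives
the asymptotics of $\SR(X_I)$ and $\SR_0(X_I)$.
\end{proof}

\end{document}
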